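\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\def\C{{\bf C}}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Counterexamples to the Thomas-Yau conjectures]{Counterexamples to the Thomas-Yau conjectures with almost constant phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a compact Calabi-Yau manifold. Thomas, and Thomas-Yau, conjectured that a stable Lagrangian in $Y$ is Hamiltonian isotopic to a special Lagrangian, which the mean curvature flow should find. We show that both conjectures fail in their original form, even when the phase is arbitrarily close to a constant. On a K3 surface we construct stable tori whose Hamiltonian isotopy class contains no special Lagrangian, and no sequence whose phase tends to a constant. We give counterexamples to the Thomas-Yau conjecture in every dimension $n\geq2$, and for $n\geq4$ they fill an open set of Lagrangians. We also prove that the flow can become singular when a special Lagrangian representative exists.
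\end{abstract}

\maketitle

\section{Introduction}

Mirror symmetry pairs two existence problems in differential geometry. On the symplectic side one looks for special Lagrangian submanifolds, and on the complex side for solutions of the deformed Hermitian-Yang-Mills equation \cite{LYZ}. In each case existence is expected to be equivalent to a stability condition (see \cite{CS} for a survey). For line bundles, Jacob and Yau proved such an equivalence on K\"ahler surfaces \cite{JY}, and the supercritical range in higher dimensions was treated in \cite{CJY,Chen}. This paper is about the Lagrangian problem, which came first.

Let $Y$ be a compact Calabi-Yau manifold of dimension $n$, with Ricci-flat K\"ahler form $\omega$ and holomorphic volume form $\Omega$. A Lagrangian $L$ is {\it graded} if it is oriented and equipped with a real function $\theta$ such that
\begin{equation}
\label{phase}
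\Omega|_L=e^{i\theta}\,dV_L,
\end{equation}
and it is {\it special} if $\theta$ is constant. We write $Z(L)=\int_L\Omega$, and $\hat\theta(L)$ for the argument of $Z(L)$, lifted to $\R$ by the grading. Unless we say otherwise, Lagrangians are closed, connected and embedded.

Thomas calls $L$ {\it stable} if it is not Hamiltonian isotopic to a graded connected sum $L_1\#L_2$ with $\hat\theta(L_1)\geq\hat\theta(L_2)$. He conjectured that a stable Lagrangian is Hamiltonian isotopic to a special one \cite[Conjecture 5.2]{T}. Thomas and Yau then introduced the following condition on $L$:
\begin{equation}
\label{TY}
\begin{gathered}
\text{if $L$ is Hamiltonian isotopic to a graded sum $L_1\#L_2$,}\\
\text{then $\hat\theta(L_1)$ and $\hat\theta(L_2)$ do not both lie in $(\inf\nolimits_L\theta,\sup\nolimits_L\theta)$.}
\end{gathered}
\end{equation}
They conjectured that under \eqref{TY} the mean curvature flow of $L$ exists for all time, and converges to a special Lagrangian in the Hamiltonian isotopy class of $L$ \cite[Conjecture 7.3]{TY}.

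Neves showed that the flow can be singular in any Hamiltonian isotopy class on a Calabi-Yau surface, using initial data whose phase has large variation \cite{N}. Attention has since centered on Lagrangians with $|\theta|<\frac\pi2$. In that range Lotay and Oliveira proved circle invariant versions of both conjectures in Gibbons-Hawking spaces \cite{LO1}. Joyce expects that in general one has to leave the Hamiltonian isotopy class, and has proposed a refined program in the derived Fukaya category \cite{J} (see also \cite{Li,HKKP}). However, we know of no earlier example of a stable Lagrangian with $|\theta|<\frac\pi2$ that is proved to have no special representative.

Our approach resembles the one that Jacob and Yau took for line bundles \cite{JY}, and goes back to Harvey-Lawson \cite{HL}. It has two ingredients. First, the volume is bounded below by the topological number $|Z|$ and decreases along the flow, so the gap between the two controls the entire evolution. Second, in dimension two the equation turns into a problem in K\"ahler geometry, governed by the positivity of a $(1,1)$ form. For line bundles this comes from completing a square, and for Lagrangians from hyperk\"ahler rotation. We apply both ingredients near a singular special Lagrangian, where they produce obstructions. Our main result is the following.

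\begin{thm}
\label{K3}
Let $X$ be a K3 surface with a special Lagrangian torus fibration that has a nodal fiber. For every $\epsilon>0$ there is a Lagrangian torus $L\subset X$, homologous to a fiber and with $|\theta|<\epsilon$, which is not Hamiltonian isotopic to a special Lagrangian. In fact, the oscillation of $\theta$ has a positive lower bound on the Hamiltonian isotopy class of $L$. For a suitable choice of $X$ these tori are stable, so the conjecture of Thomas is false.
\end{thm}

One might hope to repair the conjecture by allowing singular special Lagrangians in the closure of the isotopy class. The proof shows that this does not help: no Lagrangian in the class of $L$ lies in a small neighborhood of a homologous special Lagrangian cycle. The tori themselves are familiar in symplectic topology. They are related to the fibers as the Chekanov torus is to the Clifford torus \cite{C1,A}, and we distinguish them by Chekanov's method of looking at nearby Lagrangians (compare \cite{STV}).

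Next we consider higher dimensions. The tori of Theorem \ref{K3} bound a disc of zero symplectic area, so one could suspect that a small non-Hamiltonian perturbation always removes the obstruction. This is not the case.

\begin{thm}
\label{higher}
For every $n\geq2$ there is a compact Calabi-Yau manifold $Y$ of dimension $n$ with the following property. For every $\epsilon>0$ there is a Lagrangian $L\subset Y$ with $|\theta|<\epsilon$ that satisfies \eqref{TY} and is not Hamiltonian isotopic to a special Lagrangian. If $n\geq4$, we can arrange that the same is true of every Lagrangian sufficiently close to $L$ in $C^\infty$.
\end{thm}

This disproves the Thomas-Yau conjecture in every dimension $n\geq2$. Our last result shows that its prediction of long time existence also fails when a special Lagrangian representative is present.

\begin{thm}
\label{flow}
For every $n\geq2$ there is a compact Calabi-Yau manifold $Y$ of dimension $n$ with the following property. For all $\epsilon,T>0$ there is a Lagrangian torus $L\subset Y$ with $|\theta|<\epsilon$ that satisfies \eqref{TY} and is Hamiltonian isotopic to a special Lagrangian, and whose mean curvature flow becomes singular by time $T$.
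\end{thm}

The singularity arises because a neck is forced to close, and we do not claim this phenomenon as new. It was predicted in \cite{J}, exhibited for circle invariant surfaces in \cite{LO2}, and analyzed in \cite{LSS}. Sz\'ekelyhidi has recently shown that neck pinches of Lagrangian surfaces occur and can be stable under perturbation \cite{Sz}, and his work is the closest to Theorem \ref{flow}. Other recent constructions of singularities appear in \cite{SS,LT}. What we add is a short argument, based on calibration inequalities, in a class where \eqref{TY} can be checked. It uses a reflection symmetry, and we do not treat perturbations that break this symmetry.

We mention two limits to our results. They do not contradict the refined conjectures of \cite{J,Li}, which allow surgeries and singular representatives. Also, for $n\geq3$ our manifolds are finitely covered by the product of a K3 surface and a torus, so they do not have holonomy $SU(n)$.

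In Section \ref{setup} we fix notation, construct the K3 surfaces that we need, and verify the stability conditions. Section \ref{volume} collects the consequences of the calibration inequality. Theorems \ref{K3} and \ref{higher} are proved in Section \ref{nonexistence}, and Theorem \ref{flow} in Section \ref{singular}.

\section{The special Lagrangian equation on K3 surfaces}
\label{setup}

We first describe our conventions. Let $(X,I)$ be a K3 surface with a Ricci-flat K\"ahler form $\kappa$, and let $\eta$ be a holomorphic two form scaled so that $(\Re\eta)^2=(\Im\eta)^2=\kappa^2$. The metric $g$ is hyperk\"ahler. For a second complex structure $J$, the forms
\[
\omega:=\Re\eta=g(J\cdot,\cdot),\qquad \Omega:=\kappa-i\Im\eta
\]
are the K\"ahler form and a holomorphic volume form. The words Lagrangian and Hamiltonian always refer to $\omega$, while holomorphic refers to $I$. On a graded Lagrangian, \eqref{phase} reads
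\begin{equation}
\label{restrict}
\kappa|_L=\cos\theta\,dA,\qquad \Im\eta|_L=-\sin\theta\,dA.
\end{equation}
Thus the special Lagrangians with $\theta=0$ are the holomorphic curves. If $e_1,e_2$ is an oriented orthonormal frame of $L$, then $|Ie_1-e_2|^2=2-2\cos\theta$. Hence every $(1,0)$ form $\alpha$ satisfies
\begin{equation}
\label{CR}
|\alpha(e_2)-i\alpha(e_1)|\leq C|\theta|\,|\alpha|.
\end{equation}

\begin{defn}
We call $X$ fibered if it is equipped with a holomorphic elliptic fibration $\pi:X\to{\bf P}^1$ having a fiber $N$ that is a rational curve with one node. We write $F_b=\pi^{-1}(b)$, and $F$ for the class of a fiber.
\end{defn}

These are the surfaces that appear in Theorem \ref{K3}. We need three kinds of example. The facts about K3 surfaces used below can be found in \cite{Hu}.

\begin{lem}
\label{examples}
There are fibered K3 surfaces of each of the following types.
\begin{enumerate}
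\item[(a)] Every class in $H_2(X,\Z)$ on which $\omega$ vanishes is a multiple of $F$.
\item[(b)] All periods of $\Omega$ lie in $\Z[i]$, and $Z(F)=1$. There is an antiholomorphic isometric involution $\tau$ that preserves the fibration and $N$, with $\tau^*\eta=-\bar\eta$. It exchanges the two branches of $N$ at the node, and fixes a circle in the normalization of $N$.
\item[(c)] All periods of $\Omega$ lie in $\Z[i]$, and $Z(F)=1$. There is an antiholomorphic isometric involution $\tau$ that preserves the fibration and $N$, with $\tau^*\eta=\bar\eta$. It preserves each branch of $N$ at the node.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a real polynomial $B(t)$ of degree $12$ which takes both values $\pm2$ on the real line, and such that $B^2-4$ has simple zeros. The equation
\[
v^2=w^3-3w+B(t)
\]
defines an elliptic K3 surface $X_0$ with a section $S$ and $24$ nodal fibers. Let $\tau$ be complex conjugation. Over a real point with $B=-2$ the fiber is $v^2=(w+1)^2(w-2)$, on which $\tau$ acts as in (b). Over a real point with $B=2$ it is $v^2=(w-1)^2(w+2)$, on which $\tau$ acts as in (c).

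The fibration and its nodal fibers persist under small deformations for which $F$ stays of type $(1,1)$. By the local Torelli theorem, $[\Re\eta]$ then sweeps out an open subset of $F^\perp\otimes\R$. A very general choice gives (a), since $F$ is primitive.

The map $\tau^*$ acts by $-1$ on $S$ and $F$. Let $E_\pm$ be its eigenspaces in the orthogonal complement of these two classes. Again by the local Torelli theorem, the small deformations that retain $S$, $F$ and $\tau$ are parametrized by the periods $[x_++ix_-]$, where $x_\pm\in E_\pm\otimes\R$ and $x_+^2=x_-^2$. The rays through $x_+$ and $x_-$ vary independently, so we may take both to be rational. The two kinds of real nodal fiber persist. Let $\eta$ be a real multiple of $i(x_++ix_-)$ in case (b), and of $x_++ix_-$ in case (c). Scale it so that $[\Im\eta]$ is an integral class of square $2d$ with $d\geq2$.

All fibers are irreducible, so $S+(d+1)F$ is ample. It has square $2d$ and degree one on $F$. Let $\kappa$ be the Ricci-flat K\"ahler form in this class \cite{Y}. By uniqueness $\tau^*\kappa=-\kappa$, so $\tau$ is an isometry.
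\end{proof}

To pass to higher dimensions we use the flat torus $E^k=\C^k/\Z[i]^k$, with coordinates $z_j=p_j+iq_j$. The product $X\times E^k$ carries the volume form $\Omega\wedge dz_1\wedge\cdots\wedge dz_k$, and we set $T_c=\{q=c\}\subset E^k$. If $L\subset X$ is graded, then $L\times T_c$ has the same phase function as $L$.

We close this section by checking the stability conditions. In both cases the reason is homological.

\begin{lem}
\label{stable}
\begin{enumerate}
\item[(i)] If $X$ has type (a), every graded Lagrangian in the class $F$ is stable.
\item[(ii)] Let $L\subset Y$ satisfy $|\theta|<\frac\pi2$ and $Z(L)>0$. If all periods of $\Re\Omega$ on $Y$ are integer multiples of $Z(L)$, then $L$ satisfies \eqref{TY}.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose $L$ is isotopic to a graded sum $L_1\#L_2$, so that $[L]=[L_1]+[L_2]$. In case (i) each $[L_j]$ is a multiple of $F$. Thus $L_j$ has self-intersection zero, and is a torus. By a theorem of Entov-Verbitsky \cite{EV}, a Lagrangian torus of Maslov class zero in a K\"ahler K3 surface has a nonzero primitive homology class. So $[L_j]=\pm F$, and these cannot add up to $F$.

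In case (ii), the numbers $\Re Z(L_j)$ are integer multiples of $Z(L)$ with sum $Z(L)$. One of them is not positive, so the corresponding phase does not lie in $(-\frac\pi2,\frac\pi2)$.
\end{proof}

\section{The volume functional and compactness}
\label{volume}

In this section $X$ is any fibered K3 surface. Let $L$ be a graded immersed Lagrangian in the class $F$, and let $V(L)$ be its area. Integrating \eqref{restrict} gives the calibration identity
\begin{equation}
\label{excess}
V(L)-Z(F)=\int_L(1-\cos\theta)\,dA.
\end{equation}
There is also a local version. Let $\chi$ be a one form on a convex coordinate neighborhood. Filling a loop $\Gamma$ with a cone, we find
\begin{equation}
\label{cone}
\Big|\int_\Gamma\chi\Big|\leq C\sup|d\chi|\cdot{\rm length}(\Gamma)^2.
\end{equation}
We apply this to a primitive of $\kappa$. If $\Sigma$ is a compact Lagrangian surface in such a neighborhood with $|\theta|\leq1$, then
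\begin{equation}
\label{iso}
V(\Sigma)\leq2\int_\Sigma\kappa\leq C\,{\rm length}(\partial\Sigma)^2.
\end{equation}

Our first application is to identify all the special Lagrangians that could be relevant.

\begin{prop}
\label{classify}
Let $k\geq0$. Every special Lagrangian in $X\times E^k$ homologous to $F\times T_0$ has the form $F_b\times T_c$, with $F_b$ a smooth fiber.
\end{prop}

\begin{proof}
Let $L$ be such a special Lagrangian. Its volume is $Z(F)$, which is also the integral over $L$ of the closed form $\kappa\wedge dp_1\wedge\cdots\wedge dp_k$. On a unit $(k+2)$-plane this form is at most one. Equality holds only if the plane is spanned by the vectors $\partial/\partial p_j$ and a complex line in $TX$. So every tangent plane of $L$ is of this kind. It follows that $L=M\times T_c$, where $M$ is a smooth holomorphic curve in the class $F$. The effective divisors in this class are exactly the fibers of $\pi$.
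\end{proof}

Next we show that Lagrangians of almost constant phase stay close to a fiber.

\begin{prop}
\label{compact}
Let $L_j\subset X$ be graded Lagrangians in the class $F$, on which the oscillation of $\theta$ tends to zero. After passing to a subsequence, there is a fiber $F_b$, possibly singular, such that every neighborhood of $F_b$ contains $L_j$ for large $j$.
\end{prop}

\begin{proof}
Because $Z(F)>0$, we may assume $\sup|\theta|\to0$. Then $V(L_j)\to Z(F)$ by \eqref{excess}. A subsequence converges to an integral cycle in the class $F$, which is calibrated by $\kappa$. By King's theorem \cite{K} this cycle is an effective divisor, and hence a fiber $F_b$. By \eqref{restrict}, the area measures of $L_j$ converge to that of $F_b$.

Now let $m(r)$ be the area of $L_j$ in a ball of small radius $r$ about a point of $L_j$. The coarea formula and \eqref{iso} give $m\leq C(m')^2$ for almost every $r$. Since $m(r)>0$ for $r>0$, we obtain $m(r)\geq r^2/C$. So for large $j$, no point of $L_j$ can lie at a fixed distance from $F_b$.
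\end{proof}

Finally we turn to the flow. The mean curvature vector of a graded Lagrangian is $H=J\nabla\theta$. The flow preserves the Lagrangian condition, and satisfies $\dot\theta=\Delta\theta$ and $\dot V=-\int|H|^2$ (see \cite{TY}). Just as for line bundles \cite{JY}, a small value of $V-Z$ leaves little room for motion.

\begin{lem}
\label{frozen}
Let $L_t$, $t\in[0,T]$, be a smooth mean curvature flow of immersed Lagrangians in the class $F$, with $|\theta|\leq\epsilon\leq1$ at $t=0$. Then $|\theta|\leq\epsilon$ for all $t$, and for each $\varphi\in C^1(X)$,
\[
\Big|\int_{L_t}\varphi-\int_{L_0}\varphi\Big|\leq C(1+\sqrt T)\,\epsilon\,\|\varphi\|_{C^1}.
\]
\end{lem}

\begin{proof}
The first statement is the maximum principle. By \eqref{excess},
\[
\int_0^T\!\int_{L_t}|H|^2=V(L_0)-V(L_T)\leq V(L_0)-Z(F)\leq C\epsilon^2.
\]
Now integrate $\frac{d}{dt}\int\varphi=\int\big(d\varphi(H)-\varphi|H|^2\big)$ and use the Cauchy-Schwarz inequality.
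\end{proof}

\section{Stability and nonexistence}
\label{nonexistence}

In this section we construct our tori and prove Theorems \ref{K3} and \ref{higher}. We write $L\sim L'$ when two Lagrangians are Hamiltonian isotopic. The one global fact that we need is the following.

\begin{lem}
\label{displace}
Let $F_b$ be a smooth fiber and $k\geq0$. Any Lagrangian Hamiltonian isotopic to $F_b\times T_c$ intersects $F_b\times T_c$. In particular, no two distinct tori of this form are Hamiltonian isotopic.
\end{lem}

\begin{proof}
We have $c_1(X)=0$, and $F_b$ has Maslov class zero. So simple pseudoholomorphic spheres in $X$, and simple discs with boundary on $F_b$, have expected dimensions $-2$ and $-1$. A nonconstant disc gives rise to a simple one \cite{La}. Hence for a generic compatible almost complex structure there are no nonconstant spheres or discs (see \cite[Lemma 8.4]{Se}). The same holds for $F_b\times T_c$ with the product structure, since $\pi_2(E^k,T_c)=0$.

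By Chekanov's theorem \cite{C2}, the displacement energy of a closed Lagrangian is at least the smallest area of such a sphere or disc. In our case it is therefore infinite. The last statement follows because distinct tori $F_b\times T_c$ are disjoint.
\end{proof}

We now recall the action coordinates near a nodal fiber \cite{Sy,E}. Let $U$ be the preimage under $\pi$ of a small disc about $\pi(N)$. It retracts onto $N$, so $H_1(U,\Z)=\Z$ and $\omega=d\lambda$ on $U$. The first homology of a smooth fiber is generated by the vanishing cycle $\gamma_1$ and a cycle $\gamma_2$ that generates $H_1(U,\Z)$. The monodromy adds $\pm\gamma_1$ to $\gamma_2$. Set
\[
b_1=\int_{\gamma_1}\lambda,\qquad b_2=\int_{\gamma_2}\lambda.
\]
The function $b_1$ is single valued, and its zero set is an arc through $\pi(N)$. We cut the disc along one half of this arc in order to define $b_2$. After adjusting $\lambda$ by a closed form, $(b_1,b_2)$ is a homeomorphism onto a neighborhood of the origin in $\R^2$, with $N$ over the origin and the cut along $\{b_1=0,\ b_2\geq0\}$. Away from the cut these are smooth coordinates. Near a point of the cut other than the origin, the monodromy shows that
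\begin{equation}
\label{chart}
\big(b_1,\ b_2\pm\max(b_1,0)\big)
\end{equation}
are smooth coordinates, for one choice of sign. For the rest of this section we label points of the disc by $b=(b_1,b_2)$.

Choose a closed one form $\xi$ on $U$ with $\int_{\gamma_2}\xi=1$. Let $\psi^r$ be the flow of the vector field $v$ defined by $\iota_v\omega=\xi$. For small $r$, and small $b$ off the cut, we define the Lagrangian torus
\[
L(b,r):=\psi^r(F_b).
\]
The periods of $\lambda$ on $L(b,r)$ are $(b_1,b_2+r)$. Since $F_b$ has phase zero and $\psi^r$ is within $C|r|$ of the identity in $C^1$, we have $|\theta|\leq C|r|$ on $L(b,r)$, with $C$ independent of $b$.

Fix a small number $a>0$. For $s$ near zero, consider the smooth family
\[
L_s:=L\big((s,-a),\,2a\big).
\]
Our example is $L_0$. When $s\neq0$ the segment from $(s,-a)$ to $(s,a)$ misses the cut, and the tori $L((s,t),a-t)$, $t\in[-a,a]$, all have periods $(s,a)$. They form an exact Lagrangian isotopy, which extends to a Hamiltonian isotopy of $X$. Thus
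\begin{equation}
\label{nearby}
L_s\sim F_{(s,a)}\qquad\text{for }s\neq0.
\end{equation}
When $s=0$ the segment runs into the nodal fiber. The next proposition shows that no other isotopy can get around it.

\begin{prop}
\label{nospecial}
For $k\geq0$ and any $c$, the torus $L_0\times T_c$ is not Hamiltonian isotopic in $X\times E^k$ to a special Lagrangian.
\end{prop}

\begin{proof}
Suppose it were. By Proposition \ref{classify}, some Hamiltonian diffeomorphism $\phi$ takes $L_0\times T_c$ to $F_{b'}\times T_{c'}$, with $F_{b'}$ smooth. Use action-angle coordinates around this torus. For small $s$, the image $\phi(L_s\times T_c)$ is the graph of a closed one form depending smoothly on $s$. This graph is Hamiltonian isotopic to the graph of the constant form in the same cohomology class. Hence
\[
L_s\times T_c\sim F_{b(s)}\times T_{c(s)},
\]
where $b(s)$ is a smooth curve in ${\bf P}^1$. By \eqref{nearby} and Lemma \ref{displace}, $b(s)=(s,a)$ for $s\neq0$, and so also for $s=0$. In the smooth chart \eqref{chart} this curve is $(s,a\pm\max(s,0))$. It has a corner at $s=0$, which is a contradiction.
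\end{proof}

The same argument applies to $L((0,-a),r)$ for all $r$ close to $2a$, with $(s,a)$ replaced by $(s,r-a)$. We will use this remark below.

\begin{proof}[Proof of Theorem \ref{K3}]
Take $L=L_0$ with $a$ so small that $|\theta|<\epsilon$. By Proposition \ref{nospecial} it has no special representative, and by Lemma \ref{stable} it is stable when $X$ has type (a). It remains to bound the oscillation of $\theta$ from below.

Suppose there are Hamiltonian diffeomorphisms $\phi_j$ such that the oscillation on $\phi_j(L_0)$ tends to zero. By Proposition \ref{compact} we may assume $\phi_j(L_0)\subset\pi^{-1}(D_j)$, where the open discs $D_j$ shrink to a point $b'$. Fix $j$. For small $s\neq0$ the torus $\phi_j(L_s)$ also lies in $\pi^{-1}(D_j)$, and it meets $F_{(s,a)}$ by \eqref{nearby} and Lemma \ref{displace}. So $(0,a)$ is in the closure of each $D_j$. Therefore $b'=(0,a)$, and $F_{b'}$ is smooth.

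Identify a neighborhood of $F_{b'}$ with $T^2\times D\subset T^*T^2$, where $D$ is open and convex and the tori $T^2\times\{d\}$ are fibers. For large $j$ the torus $L'=\phi_j(L_0)$ lies in $T^2\times D$. Its projection to $T^2$ has degree one, because $[L']=F$. Thus the Liouville class of $L'$ is pulled back from a class $d\in H^1(T^2,\R)$, and $L'$ becomes exact when we regard $T^2\times\{d\}$ as the zero section.

A closed exact Lagrangian in a cotangent bundle meets the zero section \cite{G}, so $d\in D$. Moreover, every exact Lagrangian torus in $T^*T^2$ is Hamiltonian isotopic to the zero section \cite[Theorem B]{DGI}. Contract $L'$ fiberwise towards $T^2\times\{d\}$ by a small factor, and then apply this isotopy rescaled by the same factor. The result is an exact isotopy inside $T^2\times D$ from $L'$ to a fiber. This contradicts Proposition \ref{nospecial}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{higher}]
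Let $X$ have type (c) and set $k=n-2$. The periods of the volume form on $X\times E^k$ lie in $\Z[i]$, and $Z(L_0\times T_0)=1$. So the first statement follows from Lemma \ref{stable} and Proposition \ref{nospecial}.

Now assume $k\geq2$. Here $\tau^*\omega=\omega$ and $\tau^*\Omega=-\Omega$. The involution
\[
\iota(x,z_1,\dots,z_k)=\big(\tau x,\,-z_1,\,z_2+\tfrac12,\,z_3,\dots,z_k\big)
\]
acts freely on $X\times E^k$, and preserves the K\"ahler form and the volume form. Let $Y$ be the quotient. Pulling cycles back to the double cover, we see that its periods lie in $\frac12\Z[i]$.

We make the construction of $L_0$ equivariant. The map $\tau$ preserves each branch of $N$ and reverses its orientation. So it sends $\gamma_1$ to $-\gamma_1$ and acts trivially on $H_1(U,\Z)$. By averaging we can take $\lambda$ and $\xi$ to be $\tau$-invariant, and then $\psi^r$ commutes with $\tau$. The function $b_1$ is odd under conjugation, so its zero set is the real locus of the disc. Thus each torus $L((0,-a),r)$ is $\tau$-invariant. For $r$ near $2a$, and $c$ with $c_1=0$, define
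\[
L^{r,c}:=\big(L((0,-a),r)\times T_c\big)/\iota\subset Y,
\]
and let $L=L^{2a,0}$. These Lagrangians have $Z=\frac12$. Hamiltonian isotopies lift to the double cover, so by Proposition \ref{nospecial} and the remark after it, no $L^{r,c}$ has a special representative.

The group $H^1(L,\R)$ is the $\iota$-invariant part of $H^1(L_0\times T_0,\R)$. Since $\tau$ reverses the orientation of $L_0$, this group is spanned by $\xi,dp_2,\dots,dp_k$. These are exactly the directions in which the parameters $r,c_2,\dots,c_k$ move $L$. By the Weinstein neighborhood theorem, every Lagrangian close to $L$ is therefore Hamiltonian isotopic to some $L^{r,c}$, and has no special representative. For small $a$ it also has $|\theta|<\epsilon$, and it satisfies \eqref{TY} by Lemma \ref{stable}.
\end{proof}

\section{The mean curvature flow and singularity formation}
\label{singular}

Throughout this section $X$ has type (b), so that $\tau^*\omega=-\omega$ and $\tau^*\kappa=-\kappa$. We will show that a symmetric neck of small phase imposes a one-sided bound on the Lagrangian potential. We then perturb a fiber so that the flow has to violate this bound.

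We begin by choosing coordinates at the node $o$ of $N$. Let $y$ be a local defining function of one branch, and set $x=\overline{y\circ\tau}$. Regard $\pi$ as a local function, using a real coordinate on the base centered at $\pi(N)$. Then $\pi=uxy$ for a unit $u$ with $u\circ\tau=\bar u$, and we may assume $u(o)>0$. Multiplying $x$ and $y$ by $\sqrt u$, we arrive at holomorphic coordinates in which
\[
\pi=xy,\qquad\tau(x,y)=(\bar y,\bar x),\qquad\eta=G\,dx\wedge dy.
\]
The fixed locus of $\tau$ is locally $R=\{x=\bar y\}$, and both $\omega$ and $\kappa$ vanish on it. The function $G$ is real on $R$. Replacing $\eta$ by $-\eta$ if necessary, we assume $G(o)>0$. We write $P_\rho=\{|x|\leq\rho,\ |y|\leq\rho\}$, for small $\rho$.

Two local forms will play a role. The first is the radial primitive of $\eta$,
\[
\alpha=\Big(\int_0^1t\,G(tx,ty)\,dt\Big)(x\,dy-y\,dx).
\]
It satisfies $|\alpha|\leq C\rho$ on $P_{2\rho}$, and $\tau^*\alpha=-\bar\alpha$. In particular $\Re\alpha$ restricts to zero on $R$. The second is the closed semipositive $(1,1)$ form
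\[
\nu=G(\bar y,y)\,i\,dy\wedge d\bar y,
\]
which is pulled back from the $y$-plane. It has been chosen so that $\nu=\Im\eta$ on $R$. Let $\beta$ be its radial primitive in the $y$-plane, so that $|\beta|\leq C|y|$.

Consider a Lagrangian immersion of a compact annulus $A$ into $P_{2\rho}$, with boundary circles $\Gamma_0$ and $\Gamma_1$, which maps $\Gamma_0$ into $R$. The pullback of $\Re\alpha$ is closed and vanishes along $\Gamma_0$. It therefore equals $df$ for a unique function $f$ on $A$ with $f=0$ on $\Gamma_0$. We call $f$ the {\it potential}.

\begin{prop}
\label{onesided}
Suppose that $|\theta|\leq\epsilon\leq1$ on such an annulus, that $\Gamma_1$ has length at most $7\rho$ in the coordinates $(x,y)$, and that
\[
\epsilon^2+\Big|\int_{\Gamma_1}\beta\Big|\leq E\leq\frac13.
\]
Then
\[
\min_{\Gamma_1}f\leq C\Big(\epsilon\rho^2+E\log\frac1E\Big),
\]
where $C$ depends only on $X$ and the coordinates.
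\end{prop}

\begin{proof}
Identify $A$, with its induced metric and orientation, conformally with a cylinder $[0,\Lambda]\times\R/2\pi\Z$. Use coordinates $(s,\sigma)$ with $s=0$ on $\Gamma_0$. Let $m(s)$ be the area of the part over $[0,s]$, let $\ell(s)$ be the length of the circle at height $s$, and set
\[
B(s)=\int_{\{s\}\times S^1}\Im\alpha.
\]

We first show that the area decays along the cylinder. A primitive of $\kappa$ has zero integral over $\Gamma_0$, because $\kappa$ vanishes on the disc $R\cap P_{2\rho}$. So the proof of \eqref{iso} gives $m(s)\leq C\ell(s)^2$. On the other hand $\ell(s)^2\leq2\pi m'(s)$, since the coordinates are conformal. Together with $m(\Lambda)\leq C\ell(\Lambda)^2\leq C\rho^2$, this yields
\begin{equation}
\label{decay}
m(s)\leq C\rho^2e^{-c(\Lambda-s)}
\end{equation}
for a fixed $c\in(0,1)$. Dividing the cylinder into pieces of unit length and using the Cauchy-Schwarz inequality, we deduce
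\begin{equation}
\label{sums}
\int_0^\Lambda m(s)\,ds\leq C\rho^2,\qquad\int_0^\Lambda\ell(s)\,ds\leq C\rho.
\end{equation}

Next we express the potential in terms of $B(0)$. By \eqref{restrict} and Stokes' theorem, $|B(s)-B(0)|\leq\epsilon\,m(s)$. By \eqref{CR},
\[
\partial_sf=\Re\alpha(\partial_s)=\Im\alpha(\partial_\sigma)+O\big(\epsilon\rho\,|\partial_\sigma|\big).
\]
Integrating over the cylinder and using \eqref{sums}, we obtain
\begin{equation}
\label{average}
\int_{\Gamma_1}f\,d\sigma=\Lambda B(0)+O(\epsilon\rho^2).
\end{equation}

We now bound $B(0)$ in two ways. The first uses the positivity of $\nu$. Applying \eqref{CR} to $dy$ gives
\[
\nu(e_1,e_2)\geq2G(\bar y,y)\big(|dy(e_1)|^2-C\epsilon\,|dy(e_1)|\big)\geq-C\epsilon^2.
\]
The form $\Im\alpha-\beta$ is closed on the disc $R\cap P_{2\rho}$, so
\begin{equation}
\label{sign}
B(0)=\int_{\Gamma_0}\beta=\int_{\Gamma_1}\beta-\int_A\nu\leq CE.
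\end{equation}
For the second bound, assume $\Lambda\geq1$. By \eqref{cone} we have $|B(s)|\leq C\ell(s)^2\leq Cm'(s)$, and so $|B(0)|\leq Cm'(s)+m(s)$. Integrating over $s\in[0,1]$ and using \eqref{decay} gives
\begin{equation}
\label{long}
|B(0)|\leq Ce^{-c\Lambda}.
\end{equation}
We use \eqref{sign} if $c\Lambda\leq\log(1/E)$, and \eqref{long} otherwise. In both cases $\Lambda B(0)\leq CE\log(1/E)$, and the proposition follows from \eqref{average}.
\end{proof}

Now we choose the perturbation. Let $\tilde N$ be the normalization of $N$, a sphere with a smooth induced metric. Let $o^+\in\tilde N$ be the preimage of the node on the branch $\{y=0\}$. The fixed circle of $\tau$ divides $\tilde N$ into two open discs, which $\tau$ exchanges. Let $D^+$ be the one containing $o^+$. Take a function $h_0\geq0$ on $X$, supported in a small ball about a point of $D^+\setminus\{o^+\}$ and positive at that point, and set
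\[
h=h_0\circ\tau-h_0.
\]
Let $u$ solve the heat equation on $\tilde N$ with initial value $h$. It is odd under $\tau$, so it vanishes on $\partial D^+$. By the strong maximum principle,
\begin{equation}
\label{heat}
u(o^+,t)<0\qquad\text{for all }t>0.
\end{equation}

Let $\phi_\delta$ be the time $\delta$ flow of the Hamiltonian vector field $J\nabla h$. It commutes with $\tau$, since $h$ is odd and $\tau$ anticommutes with $J$. For small $\delta>0$ define
\[
L^\delta:=\phi_\delta(F_b),\qquad b=\delta^2,
\]
where $F_b$ is now the fiber given near $o$ by $xy=b$. This is a $\tau$-invariant torus, Hamiltonian isotopic to the smooth special Lagrangian $F_b$. Its phase satisfies $|\theta|\leq C_0\delta$, with $C_0$ depending only on $X$ and $h$. Also, $\theta/\delta$ converges to $\Delta h$ smoothly away from $o$ as $\delta\to0$.

\begin{proof}[Proof of Theorem \ref{flow}]
Set $Y=X\times E^{n-2}$ and $L=L^\delta\times T_0$. For small $\delta$ we have $|\theta|<\epsilon$, and \eqref{TY} holds by Lemma \ref{stable}. The flow of $L$ is the product of the flow of $L^\delta$ with $T_0$, so we may assume $n=2$.

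Suppose that, for a sequence $\delta\to0$, the flow of $L^\delta$ exists as a smooth family of immersions $\Phi_t:F_b\to X$ on $[0,T]$. By uniqueness of the flow, $\Phi_t\circ\tau=\tau\circ\Phi_t$. Set $\mu=-u(o^+,T)$, which is positive by \eqref{heat}.

We first describe the flow away from the node. By Lemma \ref{frozen}, $|\theta|\leq C_0\delta$ for all $t$, and the area measures converge to that of $N$, uniformly in $t\in[0,T]$. Away from $o$ the limit is smooth and has multiplicity one. White's local regularity theorem \cite{W} then shows that the flows converge smoothly to $N$, with multiplicity one, on compact subsets of $(X\setminus\{o\})\times(0,T]$. The initial surfaces also converge smoothly away from $o$, so by pseudolocality \cite{CY} the convergence holds up to $t=0$.

The functions $\theta/\delta$ are bounded and solve the heat equation along the flow. By Schauder estimates, a subsequence converges smoothly on compact subsets of $(N\setminus\{o\})\times[0,T]$. The limit is a bounded solution of the heat equation with initial value $\Delta h$. Such a solution is unique, because points have zero capacity on a surface. Therefore
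\begin{equation}
\label{linear}
\theta/\delta\longrightarrow\Delta u=\dot u
\end{equation}
smoothly on these sets. Since $H=J\nabla\theta$, it follows that $\Phi_t-\Phi_0=O(\delta)$ in $C^1$ on the part of $F_b$ outside any fixed neighborhood of $o$.

We now turn to the neck. Fix $\rho$ so small that $h$ vanishes near $P_{2\rho}$, and consider the annulus
\[
A=\{xy=b,\ \sqrt b\leq|x|\leq\rho\}\subset F_b.
\]
Its boundary circle $\Gamma_0=\{|x|=\sqrt b\}$ is fixed pointwise by $\tau$, so $\Phi_t(\Gamma_0)$ stays in the fixed locus. Near $\partial P_{2\rho}$, the surface $\Phi_t(F_b)$ is a graph of multiplicity one over $N$. This graph is already accounted for by points that started near $\partial P_{2\rho}$ and have moved a distance $O(\delta)$. So for small $\delta$ no point of $A$ reaches $\partial P_{2\rho}$, and $\Phi_t(A)\subset P_{2\rho}$ for all $t$.

On the other boundary circle $\Gamma_1=\{|x|=\rho\}$, the function $y\circ\Phi_t$ is $O(\delta)$ in $C^1$. Thus the integral of $\beta$ over $\Phi_t(\Gamma_1)$ is $O(\delta^2)$, with a constant that may depend on $\rho$. Let $f_t$ be the potential of $\Phi_t|_A$. Proposition \ref{onesided} applies with $\epsilon=C_0\delta$ and $E=O(\delta^2)$, and gives
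\begin{equation}
\label{upper}
\min_{\Gamma_1}f_T\leq C\rho^2\delta+o(\delta),
\end{equation}
where $C$ is independent of $\rho$.

It remains to compute $f_T$ from the flow. Since $\iota_H\omega$ restricts to $-d\theta$, Cartan's formula shows that $\dot f-\Re\alpha(H)+\theta$ is constant on $A$ at each time. On $\Gamma_0$ all three terms vanish. Indeed, $f=0$ there by definition, $H$ is tangent to $R$ by symmetry, and $\theta$ is odd under $\tau$ because $\tau^*\Omega=-\bar\Omega$ and $\tau$ reverses the orientation of $F_b$. Hence
\[
\dot f=\Re\alpha(H)-\theta.
\]
At $t=0$ the form $\alpha$ is a bounded multiple of $b\,dx/x$ on $A$, so $f_0=O(b\log\frac1b)=o(\delta)$. On $\Gamma_1$ we have $|\alpha|\leq C\rho$, and \eqref{linear} gives $|H|\leq\delta\sup|\nabla\dot u|+o(\delta)$. Integrate in time, using \eqref{linear} and the fact that $h=0$ near $o^+$. As $u$ is smooth on $\tilde N\times[0,T]$, we find on $\Gamma_1$ that
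\begin{equation}
\label{lower}
f_T\geq-\delta\,u(o^+,T)-C\rho\,\delta-o(\delta)=(\mu-C\rho)\,\delta-o(\delta),
\end{equation}
where again $C$ is independent of $\rho$.

Compare \eqref{upper} and \eqref{lower}, divide by $\delta$, and let $\delta\to0$. We obtain $\mu\leq C(\rho+\rho^2)$, which is false for small $\rho$. Thus, for all small $\delta$, the flow of $L^\delta$ becomes singular by time $T$.
\end{proof}

\end{document}
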